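\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\CAT}{\mathrm{CAT}}
\newcommand{\Int}{\operatorname{int}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{Tameness via cores of branched covers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

A 3-manifold is {\it tame} if it is homeomorphic to the interior of a
compact manifold. Marden \cite{Marden} asked whether complete
hyperbolic 3-manifolds with finitely generated fundamental group are
tame, and Agol \cite{Agol} and Calegari--Gabai \cite{CG} showed that
they are. Agol's theorem allows pinched negative curvature, provided
the cusps are hyperbolic. We give a short proof of it. What we obtain,
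in theorem \ref{tame}, is that {\it a complete 3-manifold with
curvature $\le-1$, hyperbolic cusps and finitely generated fundamental
group is tame}. No lower curvature bound is needed, so for such
manifolds this also answers a question recorded in
\cite[\S2]{Belegradek}.

The theorem was preceded by the work of Thurston \cite{Thurston}, by
Bonahon's solution for freely indecomposable groups \cite{Bonahon},
and by the results of Canary \cite{Canary}, Canary--Minsky \cite{CM}
and Souto \cite{Souto}; see \cite{Survey} for the history. Choi
\cite{Choi} gave another proof in the absence of cusps. Soma
\cite{Soma} simplified the argument of Calegari and Gabai, and Bowditch
\cite{Bowditch} wrote a detailed account which also treats arbitrary
cusps in pinched curvature, a case we do not consider.

Soma's proof is the shortest we know, and the closest to ours. It
encloses a link of closed geodesics by a surface of bounded genus and
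pulls the surface tight. To find the surface it uses the end
reductions of Brin--Thickstun \cite{BT}, Myers' theorem on their
fundamental groups \cite{Myers}, and the tameness of covers of certain
compact 3-manifolds, which rests on Thurston's hyperbolization theorem.
It also quotes Bonahon's theorem on exiting geodesics, and it ends by
quoting a tameness criterion from \cite{Souto} or \cite{CG}. We use
none of these results, and no previously known case of the conjecture.
We also have no use for convex hulls, the Margulis lemma, geometric
limits or interpolation of surfaces.

The main simplification is proposition \ref{cover}, which as far as we
know is new. Since $\pi_1(M)$ is finitely presented, it can be
recovered from a finitely generated subgroup of the group of a link
$\alpha\subset M$ by killing finitely many meridians. The relative core
theorem, applied to this subgroup, gives at once a branched cover of
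$M$ with the same fundamental group, in which $\alpha$ lies in a compact
core. The boundary of this core is the enclosing surface. We tighten it
so that it touches $\alpha$. It is then trapped in a region where the
branched cover is a copy of $M$, and so it yields an {\it embedded}
surface in $M$. If $\alpha$ reaches far into an end, the whole surface
lies far out in that end. Tightening once more, against a fixed link,
shows that the surfaces obtained in this way are parallel.

Cusps are removed in section \ref{cusps}. Sections \ref{geodesics},
\ref{diameter} and \ref{tightening} contain the geometric lemmas,
section \ref{branched} the branched cover, and section \ref{tameness}
the proof of the theorem.

Much of the strategy is borrowed. Branching along a diskbusting
geodesic is due to Canary \cite{Canary} and was developed by Agol,
whose reduction of the cusped case we follow. Enclosing geodesics in
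order to force a surface out of an end is the idea of Calegari and
Gabai. Straightening in the completed universal cover of a link
complement is Soma's. Pulling exiting surfaces back to a fixed compact
set is Souto's. All of these steps are proved below in the form in
which we need them.

\section{Definitions}

Let $M$ be a complete connected Riemannian 3-manifold with sectional
curvature bounded above by a negative constant, let $X$ be its
universal cover, and let $\Gamma=\pi_1(M)$. Fix $x_0\in M$ and write
$B(r)$ for the closed ball of radius $r$ about $x_0$. A {\it geodesic
link} is a finite disjoint union of simple closed geodesics.

We refer to \cite{BH} for $\CAT(\kappa)$ spaces. A complete, simply
connected length space which is locally $\CAT(\kappa)$, $\kappa<0$, is
$\CAT(\kappa)$. The {\it translation length} of an isometry $c$ of such
a space is $\inf_z d(z,cz)$. If it is positive then $c$ has a unique
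axis, the limit of the segments $[c^{-n}z,c^nz]$; local compactness is
not needed for this (see \cite{DSU}). A nontrivial element of $\Gamma$
with translation length zero is {\it parabolic}.

A {\it cusp} is a closed subset of $M$ isometric to the quotient of a
horoball, in a space of constant negative curvature, by a nontrivial
discrete parabolic group. We say that $M$ has {\it hyperbolic cusps} if
there is a family of disjoint cusps such that every parabolic element is
conjugate into the fundamental group of one of them. The manifolds of
\cite{Agol} have this property, because the short loops in a parabolic
class lie in a noncompact component of the thin part.

We use two standard comparison theorems.

\begin{theorem}[{\cite[Theorem 3.1]{Allcock1}, \cite[Theorem 5.1]{Allcock2}}]
\label{allcock}
Let $\lambda$ be a geodesic link in a Riemannian 3-manifold of curvature
$\le\kappa$. If a covering space of the complement of $\lambda$ is
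metrically completed along $\lambda$, the result is locally
$\CAT(\kappa)$.
\end{theorem}

\begin{theorem}[Reshetnyak \cite{Reshetnyak}]\label{reshetnyak}
For any geodesic triangle in a $\CAT(-1)$ space, there is a 1-Lipschitz
map from the solid comparison triangle in $\HH^2$ to the space, taking
each side isometrically to the corresponding side.
\end{theorem}

\section{Cores and incompressible surfaces}

\begin{theorem}[Scott \cite{Scott}, McCullough \cite{McC}]\label{core}
Let $W$ be a 3-manifold with $\pi_1(W)$ finitely generated, and let
$F\subset\partial W$ be a compact subsurface. There is a compact
connected submanifold $R$ with $R\cap\partial W=F$ such that
$\pi_1(R)\to\pi_1(W)$ is an isomorphism. In particular $\pi_1(W)$ is
finitely presented.
\end{theorem}

If $W$ is open, orientable, irreducible and not simply connected, then
capping the boundary spheres of $R$ with balls in $W$ makes $R$
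irreducible. We call an irreducible $R$ a {\it compact core}.

\begin{theorem}[McCullough--Miller--Swarup \cite{MMS}]\label{unique}
If $C$ and $Y$ are compact cores of such a manifold $W$, there is a
homeomorphism $C\to Y$ which is homotopic in $W$ to the inclusion of
$C$.
\end{theorem}

A closed connected orientable surface of positive genus in a 3-manifold
is {\it incompressible} if it is $\pi_1$-injective.

\begin{theorem}\label{surfaces}
Let $S$ be an embedded incompressible surface in an orientable
irreducible 3-manifold.
\begin{enumerate}
\item If $f$ is homotopic to the inclusion of $S$, then every
neighborhood of $f(S)$ contains an embedded surface homotopic to $S$.
\item An embedded surface which is homotopic to $S$ and disjoint from it
cobounds a product with $S$.
\item If the 3-manifold is $F\times[0,1]$, with $F$ a closed surface,
then $S$ is isotopic to a level surface.
\end{enumerate}
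\end{theorem}

Part (1) is due to Freedman--Hass--Scott \cite{FHS} and Bonahon
\cite{Bonahon}; see \cite[Theorem 2.5]{CM} or \cite[Theorem 3.1]{BS}.
Parts (2) and (3) are due to Waldhausen \cite[\S3, \S5]{Waldhausen}.

If a link with homotopically nontrivial components is removed from an
open orientable irreducible 3-manifold, what remains is irreducible,
and hence aspherical. Two maps of a surface into it are therefore
homotopic as soon as they agree on $\pi_1$ up to conjugacy.

\section{Removing the cusps}\label{cusps}

This section is independent of the rest of the argument. It is the only
place where we need residual finiteness of Haken manifold groups or the
theory of finite group actions. Neither depends on tameness.

\begin{proposition}\label{reduction}
If theorem \ref{tame} holds for orientable manifolds without
parabolics, then it holds in general.
\end{proposition}

\begin{proof}
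By Tucker \cite{Tucker}, an open manifold covered by $\RR^3$ is tame if
and only if each complementary component of each compact polyhedron has
finitely generated fundamental group. So tameness descends from finite
covers, and we may assume that $M$ is orientable.

Shrink the cusps, so that each lies inside a larger one at distance at
least 1 from its boundary. The essential loops meeting the boundary of a
given cusp then have lengths bounded below. By convexity of
displacement functions, freely homotopic loops of length $\le\delta$
are homotopic through loops of length $\le\delta$. It follows that
essential loops in different cusps are not freely homotopic. Given $k$
cusps, apply theorem \ref{core} to the complement of their interiors,
with $F$ consisting of one essential annulus on the boundary of each.
This gives $k$ disjoint, essential, pairwise non-homotopic curves on a
closed surface of total genus at most $b_1(M)$. So there are at most
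$3b_1(M)$ cusps.

Choose a primitive element $\gamma_i$ in each cusp group. The group
$\Gamma$ is residually finite \cite{Hempel}, so for any $n$ there is a
finite regular cover $M_1\to M$ whose group contains none of the
elements $\gamma_i,\dots,\gamma_i^n$. Let $\Phi$ be the deck group. Up
to a constant factor, each cusp of $M_1$ has the metric
\[
dr^2+\tfrac14e^{2r}(d\theta^2+dy^2),\qquad r\le R,\quad
\theta\in\RR/2\pi\ZZ,\quad y\in\RR,
\]
divided in the rank two case by a translation of $(\theta,y)$. Here the
$\theta$-circles cover $\gamma_i$, and $R$ is large when $n$ is. As in
the $2\pi$ theorem \cite{BlH}, replace the cusp by the tube
$0\le r\le R$ with metric
\[
dr^2+a^2d\theta^2+b^2dy^2,\qquad
a,b=\tfrac12\bigl(e^r\mp\chi(r-R)e^{-r}\bigr),
\]
where $\chi$ is a fixed smooth function equal to 1 on $(-\infty,-2]$ and
to 0 on $[-1,\infty)$. The curvatures $-a''/a$, $-b''/b$, $-a'b'/ab$
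are close to $-1$ for large $R$. We obtain a complete manifold $Q$ with
curvature bounded above by a negative constant, finitely generated
fundamental group, and an isometric action of $\Phi$. If $\ell$ is the
union of the cores of the tubes, then $Q-\ell\cong M_1$, and each core
is fixed pointwise by a nontrivial element of $\Phi$.

Each tube is compact or simply connected and has a collar, so the
essential loops of $Q$ that meet a tube have lengths bounded below. If
$Q$ had a parabolic class, its short representatives would therefore
be homotopic to each other outside the tubes. They would define a
parabolic class of $M_1$ with arbitrarily short representatives both
outside and inside the cusps, and hence also on their boundaries. This
is impossible. So $Q$ has no parabolics, and is tame by hypothesis.

It remains to show that each end of $Q$ has a neighborhood
$F\times[0,\infty)$ on which its stabilizer $\Psi\subset\Phi$ acts
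through the first factor. For then $\ell$, being a union of components
of fixed sets, is vertical near infinity, so $M_1$ is tame, and so is
$M$.

If $Q$ is simply connected, use polar coordinates about a fixed point
of $\Phi$. Otherwise the end has a neighborhood $E_0=F\times[0,\infty)$
with $F$ of positive genus. Choose neighborhoods $E_0\supset E_1\supset
E_2\supset E_3$ of the end, where $E_1$ is open, $\Psi$-invariant and
arbitrarily far out, $E_2=F\times[t,\infty)$, and $E_3$ is a
$\Psi$-invariant submanifold with compact boundary. By the equivariant
loop theorem \cite{MY}, we may compress $\partial E_3$ equivariantly in
$E_1$ until every component is a sphere or is incompressible in $E_1$.
Not all are spheres, for homological reasons. Every loop on the
resulting surface is homotopic in $E_1$ into $E_2$, and
$\pi_1(E_2)=\pi_1(E_0)$. So the components which are not spheres are
incompressible in $E_0$, and hence isotopic to level surfaces. The
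outermost one is $\Psi$-invariant.

Thus the end is cut by invariant surfaces into copies of
$F\times[0,1]$. A smooth finite group action on $F\times[0,1]$, where
$F\ne S^2$ is closed and orientable, is conjugate to a product action
\cite[Theorem 8.1]{MS}. Concatenating these product structures finishes
the proof.
\end{proof}

{\it From now until theorem \ref{tame}, $M$ is noncompact and
orientable, and $\Gamma$ is finitely generated, has no parabolics, and
is neither trivial nor cyclic.} In a discrete group, two axes with a
common endpoint coincide. So $\Gamma$ fixes no point of $\partial X$ and
contains no $\ZZ^2$.

\section{Closed geodesics}\label{geodesics}

The first lemma is a version of \cite[Lemma 5.5]{Canary}.

\begin{lemma}\label{generic}
After a bi-Lipschitz change of metric, $M$ has curvature $\le-2$, and
its primitive closed geodesics are simple and pairwise disjoint.
\end{lemma}

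\begin{proof}
Scale so that the curvature is $\le-1$. The smooth functions $u$ with
$|u|,|\nabla u|,|\nabla^2u|\le\eta$ form a closed subset of
$C^\infty(M)$, and so a Baire space. For small $\eta$, multiplying the
metric by $e^{2u}$ leaves the curvature $\le-1/2$. Each nontrivial
conjugacy class has a unique geodesic for this metric. It stays in a
compact set as $u$ varies, by stability of quasigeodesics, and so it
depends continuously on $u$.

Fix finitely many primitive classes, distinct up to inversion. The set
of $u$ for which their geodesics form a link is open. To see that it is
dense, we may start from a $u$ satisfying the bounds with a smaller
$\eta$. The geodesics have finitely many crossings. Near each crossing,
move the strands to nearby disjoint geodesic segments, and rejoin them
to the old curves along fixed arcs away from the crossings. The
curvature vector of the new link is $C^\infty$-small and is supported on
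those arcs. It is the gradient along the link of a $C^\infty$-small,
compactly supported function $w$ vanishing on the link, and the link is
geodesic for $u+w$.

Since $\Gamma$ is countable, some $u$ works for all finite collections.
Now rescale.
\end{proof}

We use this metric from now on. The next lemma replaces Bonahon's
theorem on exiting geodesics. It is easier because we do not ask the
whole geodesic to lie far out.

\begin{lemma}\label{dichotomy}
Let $e$ be an end of $M$. Either $e$ has a neighborhood
$F\times[0,\infty)$, with $F$ a closed surface, or every neighborhood of
$e$ meets a closed geodesic.
\end{lemma}

\begin{proof}
A point $x$ is {\it critical} for $d(x_0,\cdot)$ if every vector at $x$
makes an angle $\le\pi/2$ with some shortest geodesic from $x$ to $x_0$.
If some neighborhood of $e$ has no critical points, then the isotopy
lemma of Grove and Shiohama \cite{GS,Cheeger} gives a product
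neighborhood.

Otherwise there are critical points $x_n\to e$. Each is joined to $x_0$
by two shortest geodesics which meet at $x_n$ at an angle $\ge\pi/2$. So
if $o\in X$ is a lift of $x_0$, there are $\gamma_n\in\Gamma$ such that
$[o,\gamma_no]$ passes within distance 1 of a lift of $x_n$. After
passing to a subsequence, $\gamma_no\to\xi$ and $\gamma_n^{-1}o\to\xi'$
in $\partial X$. Choose $h\in\Gamma$ with $h\xi\ne\xi'$, and put
$\delta_n=h\gamma_n$. Then $\delta_no\to h\xi$ and
$\delta_n^{-1}o\to\xi'$. Hence for large $n$ the broken geodesic with
vertices $\delta_n^ko$, $k\in\ZZ$, has long segments and angles bounded
below. It is a uniform quasigeodesic, so it lies within a bounded
distance of the axis of $\delta_n$. Its segment $[o,\delta_no]$ passes
within $1+d(o,ho)$ of a lift of $x_n$. Thus closed geodesics pass within
a bounded distance of the points $x_n$.
\end{proof}

We now fix some data. Let $C$ be a compact core of $M$. Since $\Gamma$
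is not cyclic and contains no $\ZZ^2$, the components of $\partial C$
have genus at least 2. Let $g$ be the largest genus. Choose an
essential simple closed curve $c_k$ on each component, and generators
$a_1,\dots,a_m$ of $\Gamma$. Let $\alpha_0$ be the geodesic link formed
by the closed geodesics of the nontrivial elements among
\[
c_k,\qquad a_i,\qquad a_ia_j\quad(i<j).
\]
Fix $r_0$ with $\alpha_0\subset B(r_0-1)$.

\section{Diameters of surfaces}\label{diameter}

The following form of the bounded diameter lemma of Thurston and
Bonahon makes no reference to the thin part of $M$.

\begin{lemma}\label{bounded}
For each $r>0$ there is $r^+>r$ with the following property. Let $S$ be
a closed orientable hyperbolic surface of genus $\le g$, and let
$f:S\to M$ be 1-Lipschitz. Suppose that $f(x)\in B(r)$ and
$f(S)\not\subset B(r^+)$. Then the component of $f^{-1}(B(r^+))$
containing $x$ contains an essential loop $\gamma$ such that $f(\gamma)$
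is null-homotopic in $B(r^+)-B(r)$.
\end{lemma}

\begin{proof}
Since the area of $S$ is bounded, there is $L=L(g)$ such that every
point of $S$ lies on an essential simple loop of length $\le L$.

The essential loops in $M$ of length $\le L$ which meet $B(t)$ fall into
finitely many free homotopy classes. Each class has a closed geodesic,
of length $l>0$ say, and a loop in the class which stays at distance
$\ge d$ from this geodesic has length $\ge l\cosh d$. So there is
$t^*>t+L$ such that no loop of length $\le L$ in any of these classes
reaches distance $t^*$ from $x_0$. Put $n=3g-2$, $t_1=r+L$,
$t_{k+1}=t_k^*$, and $r^+=t_n+L$.

Follow a path in $S$ from $x$ until its image first reaches distance
$t_n$ from $x_0$. Choose points $x_k$ on this path with
$d(x_0,f(x_k))=t_k$, and essential simple loops $\gamma_k$ through $x_k$
of length $\le L$. The loops have disjoint images under $f$, so they are
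disjoint. As there are more than $3g-3$ of them, two are homotopic up to
orientation, say $\gamma_j$ and $\gamma_k$ with $j<k$. By the choice of
$t_j^*$, the loop $f(\gamma_j)$ is null-homotopic in $M$. Coning off a
lift to $X$ contracts it within distance $L/2$ of $f(x_j)$, and so
inside $B(r^+)-B(r)$.
\end{proof}

\section{Tightening a surface against a link}\label{tightening}

We straighten surfaces in the space used by Soma \cite{Soma}. The
additional point is that a suitable choice of vertex makes the surface
touch the link. For the use of comparison triangles to produce a
Lipschitz map from a hyperbolic surface, compare \cite{MB}.

\begin{lemma}\label{tight}
Let $P$ be a complete, connected, locally $\CAT(-2)$ length space, and
let $\lambda\subset P$ be a geodesic link near which $P$ is an
orientable Riemannian 3-manifold. Let $S\subset P-\lambda$ be a closed
orientable surface of genus $h\ge2$. Suppose that some simple closed
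curve $c\subset S$ is essential in $P-\lambda$, and that in $P$ it is
null-homotopic or homotopic into $\lambda$. Then there are a hyperbolic
metric on $S$ and a 1-Lipschitz map $f:S\to P$ such that:
\begin{enumerate}
\item $f(S)$ meets $\lambda$;
\item for each small $\eps>0$, $f$ is homotopic to a map
$f_\eps:S\to P-\lambda$ which agrees with the inclusion on $\pi_1$, up
to conjugacy, by a homotopy whose nonconstant tracks lie in normal discs
to $\lambda$ of radius $\eps$.
\end{enumerate}
\end{lemma}

\begin{proof}
{\it The space $Z$.} The universal cover $\widetilde P$ is $\CAT(-2)$,
and so contractible. By Mayer--Vietoris, the meridian of a lift of a
component of $\lambda$ has infinite order in the first homology of the
complement of that lift. Also, closed geodesics have infinite order in
$\pi_1(P)$. So the torus about each component of $\lambda$ is
$\pi_1$-injective in $P-\lambda$.

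Let $Z$ be the metric completion of the universal cover of $P-\lambda$.
It is obtained by adding a union $A$ of lines lying over $\lambda$.
About each line there are cylindrical coordinates $(t,r,\theta)$, where
$\theta\in\RR$ is defined for $r>0$. The space $Z$ is simply connected,
so it is $\CAT(-2)$ by theorem \ref{allcock}. The group
$\pi_1(P-\lambda)$ acts on $Z$, freely on $Z-A$. The natural map
$Z\to\widetilde P$ is equivariant and 1-Lipschitz, and is a local
isometry on $Z-A$. Base $\pi_1(S)$ at a point of $c$, and let it act on
$Z$ through $\pi_1(P-\lambda)$.

{\it The vertex.} We claim that some $v\in A$ is fixed by $c$ or lies on
an axis of $c$. If $c$ has positive translation length on $Z$, it has an
axis. If this axis missed $A$, it would project to an axis of $c$ in
$\widetilde P$ which does not lie over $\lambda$, contrary to the
hypothesis on $c$.

If the translation length on $Z$ is zero, then so is that on
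$\widetilde P$, and by hypothesis $c$ acts trivially on $\widetilde P$.
Take $z$ with $d(z,cz)$ very small. If $[z,cz]$ missed $A$, it would
project to a geodesic in $\widetilde P$ with equal endpoints, so $c$
would fix the point $z\notin A$. Hence $[z,cz]$ contains some $v\in A$,
and $d(v,cv)\le d(z,cz)$. Distinct points of $A$ over the same point of
$\lambda$ are a definite distance apart, so $cv=v$.

{\it The metric.} Triangulate $S$ with one vertex and with $c$ as an
edge. There are $4h-2$ triangles. Map the vertices of $\widetilde S$
equivariantly to the orbit of $v$, and assign to each edge the distance
in $Z$ between the images of its endpoints. For $s\ge0$, add $s$ to all
of these lengths and realize each triangle in $\HH^2$. Put
\[
\Theta(s)=(4h-2)\pi-(\text{total area of the triangles}).
\]
This is continuous on $[0,\infty)$. For $s>0$ the triangles are
nondegenerate, and $\Theta(s)$ is the cone angle of the surface obtained
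by gluing them. As $s\to\infty$ all their angles tend to 0, so
$\Theta(s)\to0$.

We claim that $\Theta(0)>2\pi$. Each triangle has area $<\pi$, so this
is clear if two of the triangles are degenerate at $s=0$. That happens
if some edge has length zero, since in a one-vertex triangulation of an
orientable surface each edge lies in two different triangles. So assume
that all edges have positive length and that some triangle is
nondegenerate. Then $v$ lies on the axis of $c$, and two of the edges at
$v$ make an angle $\pi$. By the triangle inequality for angles, the
angles in $Z$ between consecutive edges at $v$ add up to at least
$2\pi$. The comparison angles in curvature $-2$ are at least as large.
Those in curvature $-1$ are at least as large again, and strictly larger
in a nondegenerate triangle. This proves the claim.

So $\Theta(s)=2\pi$ for some $s>0$, and for this $s$ the triangles glue
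up to a smooth hyperbolic metric on $S$.

{\it The map.} Given a triangle of $\widetilde S$, attach three segments
of length $s/2$ to $Z$, one at the image of each vertex. The resulting
space is $\CAT(-1)$, and the free ends of the segments span a geodesic
triangle with the increased side lengths. Apply theorem
\ref{reshetnyak} and then collapse the three segments. We get a
1-Lipschitz map of our hyperbolic triangle to $Z$. On each side it is
constant for time $s/2$, runs along the geodesic at unit speed, and is
constant again for time $s/2$. Doing this for one triangle in each
orbit gives an equivariant 1-Lipschitz map $\tilde f:\widetilde S\to Z$
whose image contains $v$. It descends to a map $f$ satisfying (1).

For (2), let $\Omega\subset S$ be the preimage of the open $\eps$-tube
about $\lambda$. The possible values of the coordinate $\theta$ form a
bundle of affine lines over $\Omega$, and $\tilde f$ defines a section
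of it where $r\ge\eps/2$. Extend this to a section $\theta'$ over
$\Omega$, and replace the value $(t,r,\theta)$ of $\tilde f$ by
$(t,\max(r,\eps/2),\theta')$. The result is an equivariant map to $Z-A$,
which descends to $f_\eps$. The homotopy is linear in each normal disc.
\end{proof}

\section{Cores of branched covers}\label{branched}

We do not know yet that a geodesic link lies in a compact core of $M$.
But it always lies in a compact core of a branched cover, and this cover
can be made to agree with $M$ on any given compact set.

\begin{proposition}\label{cover}
Let $\alpha$ be a geodesic link, and let $K\subset M$ be a compact
connected submanifold with $\alpha\cup C\subset\Int K$. There are a
complete locally $\CAT(-2)$ space $\overline N$, a 1-Lipschitz map
$p:\overline N\to M$ which is a covering over $M-\alpha$, and an open
set $N\supset p^{-1}(M-\alpha)$, such that:
\begin{enumerate}
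\item $N$ is an orientable irreducible 3-manifold, and
$p_*:\pi_1(N)\to\Gamma$ is an isomorphism;
\item some $\widehat K\subset N$, open and closed in $p^{-1}(K)$, is
mapped homeomorphically onto $K$, and $p$ is a local isometry near
$\widehat K$ (we write $\widehat D$ for the copy in $\widehat K$ of a
subset $D\subset K$);
\item $\pi_1(N-\lambda)\to\pi_1(\overline N-\lambda)$ is an isomorphism
for every sublink $\lambda\subset\widehat\alpha$, including the empty
one;
\item $\widehat\alpha$ lies in the interior of a compact core $Y$ of
$N$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $G=\pi_1(M-\alpha)$. The kernel of $G\to\Gamma$ is generated by
meridians, that is, by conjugates of the boundaries of normal discs to
$\alpha$. Let $H_0\subset G$ be the image of $\pi_1(K-\alpha)$. It is
finitely generated and maps onto $\Gamma$. Since $\Gamma$ is finitely
presented, the kernel of $H_0\to\Gamma$ is the normal closure in $H_0$
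of finitely many elements. Write these as products of meridians
$\mu_1,\dots,\mu_n\in G$ and their inverses, and let
$H=\langle H_0,\mu_1,\dots,\mu_n\rangle$. The quotient of $H$ by the
normal closure in $H$ of the $\mu_j$ is a quotient of $H_0$ in which the
kernel of $H_0\to\Gamma$ dies. Hence the natural map is an isomorphism
\begin{equation}\label{iso}
H/\langle\!\langle\mu_1,\dots,\mu_n\rangle\!\rangle\cong\Gamma.
\end{equation}

Let $\overline N$ be the metric completion of the cover of $M-\alpha$
corresponding to $H$. It is locally $\CAT(-2)$ by theorem
\ref{allcock}. Let $T\subset\Int K$ be a thin closed tubular
neighborhood of $\alpha$. Completion adds a core line or circle to each
component of the preimage of $T-\alpha$, and $p$ branches about this
core with finite or infinite order. Let $N$ be the complement of the
cores of infinite order. It is an orientable 3-manifold. Since
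$H_0\subset H$, the set $K-\alpha$ lifts to the cover, and this gives
(2). Deleting a core of infinite order does not change the fundamental
group of the tube about it, so (3) follows from van Kampen's theorem.
The group $\pi_1(N)$ is a quotient of $H$ in which the $\mu_j$ die, so
$p_*$ is an isomorphism by \eqref{iso}.

For irreducibility it suffices to consider the universal cover
$\widetilde N$, which maps to $X$. A sphere in $\widetilde N$ maps into
a large generic metric ball in $X$. The lifts of $\alpha$ meet this ball
in finitely many chords, and the distance from the center has just one
critical point on each chord. So the chords form a trivial tangle: the
ball can be cut along discs missing the chords into balls each
containing at most one chord, which is unknotted. Each component of the
preimage of such a piece is a ball, or else is the universal cover of
the complement of the chord. So the preimage of the large ball consists
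of irreducible pieces glued along discs, and it is irreducible. This
proves (1).

Finally, let $W=p^{-1}(M-\Int T)$, so that $\pi_1(W)=H$. Each $\mu_j$ is
freely homotopic in $W$ to a curve on $\partial W$ which projects
homeomorphically to a meridian of $T$. Let $F\subset\partial W$ consist
of the tori $\partial\widehat T$, together with an annulus about one
such curve on each other component of $\partial W$ that contains one.
Theorem \ref{core} gives a compact $R\subset W$ with $\pi_1(R)=H$ and
$R\cap\partial W=F$. Add to $R$ the solid tori $\widehat T$, and for
each annulus the 2-handle which it bounds in the adjacent tube of $N$.
The result is a compact submanifold of $N$ whose fundamental group is a
quotient of $H$ in which the $\mu_j$ die. By \eqref{iso} this group maps
isomorphically to $\pi_1(N)$. Capping off any boundary spheres gives
$Y$.
\end{proof}

\begin{lemma}\label{boundary}
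Suppose in addition that $\alpha\supset\alpha_0$, and let $S$ be a
component of $\partial Y$. Then $S$ has genus between $2$ and $g$, and
it is incompressible in $N-\widehat\alpha_0$. It contains an essential
simple closed curve which in $N$ is null-homotopic or homotopic into
$\widehat\alpha_0$.
\end{lemma}

\begin{proof}
Both $\widehat C$ and $Y$ are compact cores of $N$. Theorem \ref{unique}
gives the genus of $S$, and also the curve, as the image of some
$\widehat c_k$.

If $S$ is not incompressible, the loop theorem gives a disc
$D\subset N-\widehat\alpha_0$ with $D\cap\partial Y=\partial D$
essential in $\partial Y$. Suppose that $D\subset Y$. Then $D$ defines a
nontrivial free splitting of $\Gamma$, and so an action on a tree
without a global fixed point. Since $D$ misses $\widehat\alpha_0$, all
the $a_i$ and $a_ia_j$ have fixed points. This contradicts Serre's lemma
\cite[I.6.5]{Serre}, which says that in this situation the group
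generated by the $a_i$ has a fixed point.

So $D$ lies outside $Y$. As $\pi_1(Y)=\pi_1(N)$, the curve $\partial D$
also bounds a disc $D'\subset Y$. The sphere $D\cup D'$ bounds a ball,
and this ball contains one of the two pieces into which $D'$ cuts $Y$.
That piece has a boundary component of positive genus, so its
fundamental group is nontrivial. But this group injects into
$\pi_1(Y)=\pi_1(N)$, a contradiction.
\end{proof}

\section{Tameness}\label{tameness}

For an end $e$ of $M$, let $U_r$ be the component of $M-B(r)$ which is a
neighborhood of $e$.

\begin{proposition}\label{exit}
Suppose that every neighborhood of $e$ meets a closed geodesic. Then for
each $r\ge r_0$ there is an embedded surface $\Sigma\subset U_r$, of
genus between $2$ and $g$, which is incompressible in $M-\alpha_0$. It
contains an essential simple closed curve which in $M$ is null-homotopic
or homotopic into $\alpha_0$.
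\end{proposition}

\begin{proof}
Let $r^+$ be given by lemma \ref{bounded}. Choose a closed geodesic
$\beta$ through a point $b\in U_{r^++1}$. By lemma \ref{generic},
$\alpha=\alpha_0\cup\beta$ is a geodesic link. Choose a proper ray
$\rho\subset U_{r^++1}$ which starts at $b$ and otherwise misses
$\alpha$. Choose $s\ge r^+$ with $\alpha\subset B(s)$, and a compact
connected submanifold $K_1$ containing $C\cup B(s^+)$ in its interior.

The image of $\pi_1(K_1-\alpha_0)$ in $\pi_1(M-\alpha_0)$ is finitely
presented, by theorem \ref{core}, so the kernel is normally generated by
finitely many loops. We may therefore choose a compact connected
submanifold $K\supset K_1$ such that every loop in $K_1-\alpha_0$ which
is null-homotopic in $M-\alpha_0$ is null-homotopic in $K-\alpha_0$.

Apply proposition \ref{cover} to $\alpha$ and $K$. The ray $\rho$ lifts
to a proper ray $\rho'$ in $N$ starting at $\widehat b\in\Int Y$. Since
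$Y$ is compact, some component $S$ of $\partial Y$ has odd intersection
number with $\rho'$. By lemma \ref{boundary} we may apply lemma
\ref{tight} to $S$, with $P=\overline N$ and $\lambda=\widehat\alpha$.
We obtain maps $f$ and $f_\eps$, where we take $\eps<1/2$. Observe that:
\begin{itemize}
\item[($*$)] if $\gamma$ is an essential loop on $S$ with
$f(\gamma)\subset\widehat K$, then $pf(\gamma)$ is not a null-homotopic
loop in $K-B(r)$.
\end{itemize}
For otherwise $f(\gamma)$ would be null-homotopic in
$\widehat K-\widehat\alpha_0$. It would also avoid the $\eps$-tube about
$\widehat\alpha_0$, and so be homotopic to $f_\eps(\gamma)$ in
$\overline N-\widehat\alpha_0$. This contradicts the incompressibility of
$S$.

{\it The surface lies in $\widehat K$.} There is $x\in S$ with
$f(x)\in\widehat\alpha$, so that $pf(x)\in B(s)$. The component of
$(pf)^{-1}(B(s^+))$ containing $x$ is mapped by $f$ into $\widehat K$,
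because $\widehat K$ is open and closed in $p^{-1}(K)$. By lemma
\ref{bounded} and ($*$), this component is all of $S$. Thus
$f(S)\subset\Int\widehat K_1$.

{\it The surface lies far out.} The map $f_\eps$ now takes values in
$N-\widehat\alpha$. It agrees there with the inclusion on $\pi_1$, so it
is homotopic to the inclusion. Hence $f_\eps(S)$ meets $\rho'$, and so
$pf(S)$ meets $U_{r^+}$. By lemma \ref{bounded} and ($*$) again, $pf(S)$
does not meet $B(r)$. Thus $pf(S)\subset U_r$.

For small $\eps$, therefore, $f_\eps(S)$ lies in the copy in
$\widehat K$ of the open set $U_r\cap\Int K_1$. Theorem
\ref{surfaces}(1), applied in $N-\widehat\alpha_0$, gives an embedded
surface homotopic to $S$ in the same open set. Its projection $\Sigma$
is embedded in $U_r\cap K_1$. It is incompressible in $K-\alpha_0$, and
so in $M-\alpha_0$ by the choice of $K$. It inherits its genus and the
required curve from $S$.
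\end{proof}

\begin{theorem}\label{tame}
Let $M$ be a complete Riemannian 3-manifold with sectional curvature
$\le-1$ and hyperbolic cusps. If $\pi_1(M)$ is finitely generated, then
$M$ is tame.
\end{theorem}

\begin{proof}
By proposition \ref{reduction} we may assume that $M$ is orientable and
has no parabolics. If $\Gamma$ is trivial or cyclic, the exponential map
identifies $M$ with a tangent space or with the normal bundle of a
closed geodesic. So we may assume that $M$ is noncompact and is as in
sections \ref{geodesics}--\ref{branched}. It suffices to show that each
end $e$ has a product neighborhood, for then the ends are isolated and
so finite in number. By lemma \ref{dichotomy} we may assume that
proposition \ref{exit} applies to $e$. It gives surfaces $\Sigma_n$
which exit $e$.

Apply lemma \ref{tight} to $\Sigma_n$, with $P=M$ and
$\lambda=\alpha_0$. The resulting map $f$ meets $B(r_0)$. It agrees with
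$f_\eps$ wherever its value is outside $B(r_0)$, and $f_\eps$ is
$\pi_1$-injective in $M-\alpha_0$. So lemma \ref{bounded} shows that
$f(\Sigma_n)\subset B(r_0^+)$. Fix a compact submanifold $K_0$ with
$B(r_0^+)\subset\Int K_0$. By theorem \ref{surfaces}(1), $\Sigma_n$ is
homotopic in $M-\alpha_0$ to an embedded surface
$\Sigma_n^-\subset\Int K_0$.

Let $E$ be the closure of the component of $M-K_0$ which is a
neighborhood of $e$. For large $n$ we have $\Sigma_n\subset\Int E$, and
by theorem \ref{surfaces}(2) the surfaces $\Sigma_n^-$ and $\Sigma_n$
cobound a product $R_n\subset M-\alpha_0$. Being connected, $R_n$ meets
$\partial E$. Any compact connected subset of $E$ which contains
$\partial E$ misses $\partial R_n$ for large $n$, and then lies in
$\Int R_n$. So the compact sets $D_n=R_n\cap E$ exhaust $E$, and after
passing to a subsequence we have $\partial E\subset\Int R_1$ and
$D_n\subset\Int R_{n+1}$.

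Now $\Sigma_n$ is incompressible in the product $R_{n+1}$, so by theorem
\ref{surfaces}(3) it cuts $R_{n+1}$ into two products. One of these is
the closure of $D_{n+1}-D_n$. The closure of $E-D_1$ is therefore
homeomorphic to $\Sigma_1\times[0,\infty)$.
\end{proof}

\end{document}
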